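\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{conj}[prop]{Conjecture}

\title{The Scaling Window of Random $k$-SAT with Growing Clause Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{center}
{\bf Abstract}
\end{center}

\noindent
We determine the limiting distribution of the number of random clauses of length $k$ on $n$ variables needed to make a formula unsatisfiable, for every $k=k(n)$ tending to infinity. The fluctuation is the sum of a Gumbel variable on the scale $2^k$ and an independent normal variable with standard deviation $k\sqrt{n/2}\,\log 2$. Thus the Gumbel law that Coja-Oghlan and Frieze proved for $k-\log_2 n\to\infty$ persists, after a shift that we compute, exactly when $2^k/(k\sqrt n)\to\infty$. When this ratio tends to zero the transition is Gaussian.

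\section{Introduction}

A clause of length $k$ on $n$ Boolean variables is a disjunction of $k$ literals. A formula is a list of clauses, and it is satisfiable if it has a solution, that is, an assignment that makes every clause true. Let $C_1,C_2,\dots$ be independent clauses, each consisting of $k$ literals drawn independently and uniformly from the $2n$ possibilities. Let $\Phi_m$ be the formula made up of the first $m$ of them, and set
\[ T=\min\{m:\Phi_m\text{ is unsatisfiable}\}. \]
The range over which $\PP(T\le m)$ rises from nearly $0$ to nearly $1$ is the scaling window of random $k$-SAT. What are the width and the shape of this window when $k$ grows with $n$?

Most of the literature concerns fixed $k$, usually with distinct variables in each clause. Friedgut \cite{fr} proved that the transition is sharp. Achlioptas and Peres \cite{ap} located it at density $2^k\log 2-O(k)$, and Coja-Oghlan and Panagiotou \cite{cp} refined this to $2^k\log2-(1+\log 2)/2+o_k(1)$. Ding, Sly and Sun \cite{dss} showed that for large $k$ the ratio $T/n$ converges to the constant $\alpha_k$ predicted by survey propagation \cite{mpz,mmz}. Recently Carenini \cite{car} proved convergence for all $k\ge3$, and Achlioptas and Vorobyev \cite{av} identified the limit. As for the window, Wilson \cite{wil} showed that its width is at least of order $\sqrt n$, and two preprints of OpenAI \cite{oai} prove that $\Var(T)=\Theta_k(n)$.

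The case of growing $k$ was taken up by Frieze and Wormald \cite{fw}, who proved that $T$ lies within $O(2^k)$ of $2^kn\log2$, in probability, when $k-\log_2n\to\infty$. Under the same hypothesis Coja-Oghlan and Frieze \cite{cf} showed that $2^{-k}T-n\log 2$ has a Gumbel limit. Liu, Gao and Xu \cite{lgx} treated $k\ge(1/2+\epsilon)\log_2n$, where they located $T$ up to $o(2^k\sqrt n)$. Liu and Zhao \cite{lz} have recently studied Poisson limits for growing $k$, along with the correlations between nearby solutions that appear once $k-\log_2n$ is bounded. To our knowledge neither the shape of the window nor the order of its width has been determined in the range between constant $k$ and $k=\log_2n-O(1)$.

We determine both throughout this range. Let $G$ and $N$ be independent, with $\PP(G\le y)=e^{-e^{-y}}$ and $N$ standard normal.

\begin{thm}\label{main}
There are real numbers $m^*=m^*(n,k)$ such that
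\[ \lim_{k\to\infty}\ \sup_{n\ge 2^{k/2}}\ \sup_{m}\ \left|\PP(T\le m)-\PP\left(m^*+2^kG+\frac{\log 2}{\sqrt2}\,k\sqrt n\,N\le m\right)\right|=0. \]
\end{thm}

\noindent
The case $n<2^{k/2}$ is covered by \cite{cf}, so the limit law is now known whenever $k\to\infty$. The window has width of order $2^k+k\sqrt n$, and its shape changes from Gaussian to Gumbel at
\[ k=\tfrac12\log_2n+\log_2\log n+O(1). \]
Because Theorem~\ref{main} is uniform in $n$, it also applies to a large fixed $k$. There it gives the leading dependence of the width on $k$, and the shape up to an error $o_k(1)$.

In the Gaussian range $m^*$ may be taken to be a median of $T$, and we do not prove a formula for it. We do compute $m^*$ whenever the Gumbel term is visible.

\begin{thm}\label{location}
If $k\le2\log_2n$ and $k\sqrt n=O(2^k)$ then
\[ m^*=n\left(2^k\log2-\frac{1+\log2}{2}-\frac{\log2+2\log^22}{8}\cdot\frac{k^2}{2^k}\right)+o(2^k). \]
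In particular, if moreover $k\sqrt n=o(2^k)$ and $m=2^k(n\log2+c+o(1))-(1+\log2)n/2$ for a constant $c$, then the probability that $\Phi_m$ is satisfiable tends to $1-e^{-e^{-c}}$.
\end{thm}

\noindent
The expression in parentheses agrees with the leading terms of the expansion of $\alpha_k$ in \cite{mmz}.

Below $k=\log_2 n$ the number of solutions is the wrong variable to study. A solution near the threshold has about $n2^{-k}$ variables that can be flipped, so solutions come in large clusters, and the rare formulas with unusually large clusters dominate the moments. We work instead with the number $Z$ of clusters. Distinct clusters are nearly orthogonal, so new clauses destroy them almost independently, and this produces the Gumbel term. The normal term comes from the formula itself: a variable that occurs more often with one sign than with the other is easier to satisfy. We show that $\log Z$ is essentially a constant plus a multiple of the sum of the squares of these imbalances. To do so we estimate the effect of a single clause on the difference of the two quantities and apply the Efron--Stein inequality. This argument needs no sharp estimate for any moment of $Z$, which is why it works however slowly $k$ grows.

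Several of our tools come from earlier work. Lemma~\ref{lem:sat} is a version of the weighted second moment argument of \cite{ap}, and Lemma~\ref{lem:geom} follows the first moment approach to clustering and frozen variables of \cite{mmoz,acr}. We reprove both because we need uniformity in $k$. Lemma~\ref{lem:cavity} amounts to one step of the survey propagation recursion \cite{mpz}. Controlling forced variables through shortened clauses, as we do in Lemma~\ref{lem:tail}, is also a feature of \cite{car,oai}. For Theorem~\ref{location} we count covers, which were studied in \cite{mmw} and underlie \cite{cp,dss}. Bohman and Hofstad \cite{bh} use the same device, a moment computation for locally maximal objects that each bundle many solutions, for independent sets in $G_{n,p}$.

Section~\ref{sec:prelim} collects the estimates that we need about the set of solutions. Section~\ref{sec:fluct} determines the fluctuations of $\log Z$, and Theorem~\ref{main} is deduced in Section~\ref{sec:law}. Section~\ref{sec:loc} contains the proof of Theorem~\ref{location}, and Section~\ref{sec:concl} some closing remarks.

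\section{Preliminary Estimates}\label{sec:prelim}

All asymptotic statements refer to an arbitrary sequence of pairs $(n,k)$ with $k\to\infty$ and $k\le2\log_2n$. It is enough to prove Theorem~\ref{main} along every such sequence. We write whp for ``with probability $1-o(1)$'', and $o_P$, $O_P$ for bounds in probability. Logarithms without a subscript are natural. Set
\[ q=2^{-k},\qquad \sigma=\frac{\log2}{\sqrt2}\,kq\sqrt n,\qquad w=1+\sigma, \]
\[ \beta=\max\{q,n^{-3/4}\},\qquad\theta=\beta^{0.9},\qquad\delta=\beta^{0.8},\qquad\rho=\beta^{0.4}. \]
Since $\beta\le2^{-3k/8}$, every fixed power of $k$ is smaller than every fixed positive power of $1/\beta$. We also have $q\ge n^{-2}$, $n\theta\ge n^{0.32}$, $n\delta\ge n^{0.4}$ and, on considering the two possible values of $\beta$,
\begin{equation}\label{eq:small}
nq^2+nq\beta^{1.2}=o(w^2).
\end{equation}
Let $m(c)=\lceil n(\log2-c\theta)/q\rceil$. We call $m$ {\em admissible} if $m(3)\le m\le m(-1)$.

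Assignments are points $x\in\{-1,1\}^n$, and for a literal $l$ we let $x(l)$ be $1$ if $l$ is true and $-1$ otherwise. The literals of a clause are always counted with multiplicity. We identify a clause or a literal with the set of assignments that satisfy it. The {\em overlap} of $x$ and $y$ is $R(x,y)=\frac1n\sum_ix_iy_i$. A random clause is violated by $x$, by both of $x,y$, and by all of $x,y,z$ with respective probabilities
\begin{equation}\label{eq:viol}
q,\qquad q^2(1+R(x,y))^k,\qquad q^3(1+R(x,y)+R(x,z)+R(y,z))^k.
\end{equation}
Let $g(R)=(1+R)^k-1-kR$. By Taylor's theorem,
\begin{equation}\label{eq:g}
0\le q\,g(R)\le k^2(0.95)^kR^2\ \text{ for }-1\le R\le0.9,\qquad g(R)\le k^2R^2\ \text{ for }|R|\le\rho.
\end{equation}
For overlaps close to $1$ we use the following bound on $H(y)=-y\log y-(1-y)\log(1-y)$:
\begin{equation}\label{eq:H}
H(y)-\left(1-(1-y)^k\right)\log2\le-y\qquad\text{for }q^{0.95}\le y\le1/20.
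\end{equation}
Indeed, if $y\le0.02/k$ then $H(y)\le y\log(e/y)\le y(0.95k\log2+1)$ and $1-(1-y)^k\ge0.99ky$. If $0.02/k\le y\le k^{-1/2}$ then $H(y)+y=o(1)$ and $(1-y)^k\le e^{-0.02}$. For larger $y$ we have $H(y)+y<1/4$ and $(1-y)^k=o(1)$.

\begin{lem}\label{lem:sat}
The formula $\Phi_{m(1)}$ is satisfiable whp.
\end{lem}

\begin{proof}
Let $m=m(1)$ and $\lambda=q/(1-kq)$. For a clause $C=(l_1,\dots,l_k)$ put
\[ \omega(x,C)=1-\lambda\sum_jx(l_j)-\lambda\prod_j(1-x(l_j))=1-\lambda-\lambda\sum_{A\subseteq[k],\,|A|\ge2}(-1)^{|A|}\prod_{j\in A}x(l_j). \]
This vanishes when $x$ violates $C$, so $\Phi_m$ is satisfiable if $X=\sum_x\prod_{j\le m}\omega(x,C_j)$ is nonzero. Let $R$ be the overlap of two independent uniform assignments. Since $kq=o(\theta)$, orthogonality of the terms above gives
\[ \frac{\EE[X^2]}{\EE[X]^2}=\EE\left[\left(1+\frac{\lambda^2g(R)}{(1-\lambda)^2}\right)^m\right]\le\EE\exp\left\{nq(\log2-\theta/2)g(R)\right\}. \]
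By (\ref{eq:g}), the values $R\le0.9$ contribute at most $\EE e^{\epsilon nR^2}\le(1-2\epsilon)^{-1/2}$, where $\epsilon=k^2(0.95)^k=o(1)$. A value $R=1-2y>0.9$ contributes at most
\[ \exp\left\{n\left[H(y)-\left(1-(1-y)^k\right)\log2-\tfrac\theta2(1-y)^k\right]\right\}\le e^{-n\theta/3}. \]
Here we use (\ref{eq:H}) if $y\ge q^{0.95}$, and $H(y)=o(\theta)$ otherwise. Thus $\PP(X\neq0)\ge\EE[X]^2/\EE[X^2]=1-o(1)$.
\end{proof}

We say that a set $S\subseteq\{-1,1\}^n$ is {\em clustered} if it can be partitioned into classes, called {\em clusters}, such that fewer than $\delta n$ coordinates are non-constant on each cluster, and points in different clusters have overlap in $[-\rho,\rho]$. Every subset of a clustered set is clustered. For an arbitrary $S$, let $Z(S)$ be the largest number of points of $S$ with pairwise overlaps at most $1/2$. This is increasing in $S$, and it is the number of clusters when $S$ is clustered.

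A {\em partial assignment} is a point $\eta\in\{-1,0,1\}^n$, and the variables and literals with value $0$ are {\em unset}. A clause is {\em forbidden} for $\eta$ if it has no true literal and at most one unset literal, and $\eta$ is {\em valid} for a formula that has no forbidden clause. If $fn$ variables are unset, a random clause is forbidden with probability $q\psi(f)$, where
\begin{equation}\label{eq:psi}
\psi(f)=(1-f)^k+2kf(1-f)^{k-1}\ge1+kf-2k^2f^2.
\end{equation}

\begin{lem}\label{lem:geom}
Let $J$ be a set of at most $n^{0.1}$ variables, and consider a formula with $m\ge m(4)$ independent uniform clauses on the variables outside $J$. The expected total number of
\begin{enumerate}
\item[(i)] pairs of solutions in $\{-1,1\}^n$ with Hamming distance at least $\delta n$ and $|R|>\rho$, and
\item[(ii)] valid partial assignments with between $\delta n$ and $2\delta n$ unset variables
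\end{enumerate}
is at most $\exp(-n^{0.3})$. If there are none of either kind then the set of solutions is clustered.
\end{lem}

\begin{proof}
For the first statement we may take $m=m(4)$. Whatever its variables are, a random clause has at most one true literal under a given assignment with probability $(k+1)q$. So excluding $J$ lowers the probability that a clause is violated by one of two given assignments, or is forbidden for a given $\eta$, by $O(k^2q|J|/n)$. This costs a factor $e^{o(n\theta)}$ in the bounds below.

By (\ref{eq:viol}), the expected number of pairs of solutions with overlap $R=1-2y$ is at most
\[ \exp\left\{n\left[H(y)-\left(1-(1-y)^k\right)\log2+9\theta\right]\right\}. \]
For $\delta\le y\le1/20$ this is at most $e^{-n\delta/4}$ by (\ref{eq:H}). The same bound holds if $R\le0.9$ and $R^2>\rho^2=\delta$, because $H(y)\le\log2-R^2/2$ and $(1-y)^k=q(1+R)^k=o(R^2)$ by (\ref{eq:g}). For $\delta\le f\le2\delta$ we have $H(f)\le f(0.8k\log2+1)$. So by (\ref{eq:psi}) the expected number of valid partial assignments with $fn$ unset variables is at most
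\[ \exp\{n[H(f)-0.9kf\log2+5\theta]\}\le e^{-n\delta}. \]
Summing over $y$ and $f$ proves the first statement.

In the absence of (i), being at distance less than $\delta n$ is an equivalence relation on solutions, and inequivalent solutions have $|R|\le\rho$. Fix a solution $x$. Unsetting a set $V$ of variables makes $x$ invalid exactly when some clause has just one literal on $V$ and this is its only true literal. Hence the sets $V$ that leave $x$ valid are closed under unions, and they include the set on which $x$ differs from any other solution. Take the union of these difference sets over the class of $x$, one at a time. Each step adds fewer than $\delta n$ variables, so in the absence of (ii) the union never reaches size $\delta n$.
\end{proof}

Let $S_m$ be the set of solutions of $\Phi_m$, and let $Z_m=Z(S_m)$. For each cluster $K$ of a clustered set, let the {\em representative} $x^K$ be its lexicographically first point, and let $U_K$ be its set of non-constant coordinates. A clause {\em kills} $K$ if all points of $K$ violate it. This requires that $x^K$ violates it, and it is guaranteed if in addition the clause avoids $U_K$. So a random clause kills $K$ with probability between $q(1-k\delta)$ and $q$. In particular, if $S_m$ is clustered then
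\begin{equation}\label{eq:decay}
\EE[Z_{m+j}\mid\Phi_m]\le Z_me^{-jq(1-k\delta)}.
\end{equation}

\section{Fluctuations of the number of clusters}\label{sec:fluct}

Let $d_i^+$ and $d_i^-$ be the numbers of positive and negative occurrences of variable $i$ in $\Phi_m$, and define
\[ h_i=q(d_i^+-d_i^-),\qquad Q_m=\frac12\sum_{i=1}^nh_i^2. \]
We put $h(l)=h_i$ if $l$ is the positive literal of $i$, and $h(l)=-h_i$ if it is the negative one. For admissible $m$ we have $\EE[h_i^2]=O(kq)$ and $\EE[h_i^4]=O(k^2q^2)$. To avoid the logarithm of zero we use
\[ F(S)=\log(Z(S)+L),\qquad L=n^{30},\qquad F_m=F(S_m). \]
Let $m_0$ be the least $m\ge m(2)$ with $\EE[F_m]\le\log L+kw$, and set $a=\EE[F_{m_0}]$. The goal of this section is the following.

\begin{prop}\label{prop:fluct}
We have $m_0\le m(0)$ and $a=\log L+kw+o(1)$. The variable $\xi=(Q_{m_0}-\EE Q_{m_0})/\sigma$ converges in distribution to $N$, and
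\[ \log Z_{m_0}=a+\sigma\xi+o_P(w). \]
\end{prop}

The proof rests on an analysis of the {\em drop}
\[ D(S,C)=F(S)-F(S\cap C)\in[0,n] \]
caused by a clause $C$ of any length. We first rule out large drops. We then compute the average value of a variable over the clusters, and use this to approximate the drop by a linear function of the $h_i$. The quantities whose moments we estimate are bounded by powers of $n$, so the exceptional event of Lemma~\ref{lem:geom} makes a negligible contribution.

\subsection{Large drops}

\begin{lem}\label{lem:tail}
Let $m$ be admissible and $D=D(S_m,C_{m+1})$. Then $\EE[D^2\one_{D>2}]=O(q^3)$.
\end{lem}

\begin{proof}
Call a literal $l$ {\em heavy} for $S$ if $D(S,l)>2$. We claim that if $S$ is clustered then at most a fraction $2\rho$ of the literals are heavy. Let $\bar x$ be the average of the representatives. If $l$ is heavy then $Z(S)>L$ and $Z(S\cap l)<e^{-2}Z(S)$, so $\bar x(l)<-1+2e^{-2}<-1/\sqrt2$. On the other hand $\frac1n\sum_i\bar x_i^2$ is the average overlap of two representatives, which is at most $\rho+1/L\le2\rho$. The claim follows.

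Since $D(S,C)\le D(S,l)$ for every literal $l$ of $C$, a drop larger than $2$ requires all literals of $C$ to be heavy. As $\rho\le2^{-0.15k}$, we obtain, for any fixed literal $l$,
\[ \EE[D^2\one_{D>2}]\le(2\rho)^{k-1}\EE[D(S_m,l)^2]+n^{-6}\le2^{-k^2/7}\,\EE[D(S_m,l)^2]+q^3. \]
If $k\ge4\sqrt{\log_2n}$ then the bound $D(S_m,l)\le n$ finishes the proof. So we may assume that $2^k=n^{o(1)}$, and it suffices to show that $\EE[D(S_m,l)^2]\le2^{4k}$.

Let $\Delta=\lfloor n^{0.01}\rfloor$ and $r_0=\lceil2\log_2n\rceil$. For $0\le r\le r_0$ let $b_r$ be the maximum of $\EE[D(S\cap B,l)^2]$ over all choices of the following:
\begin{itemize}
\item sets of variables $J\subseteq W$ with $|W|\le rk\Delta$, and a literal $l$ on a variable outside $W$;
\item a set $B\subseteq\{-1,1\}^n$ that depends only on the coordinates in $W$;
\item an integer $m'$ with $m-r\Delta\le m'\le m$.
\end{itemize}
Here $S$ is the solution set of $m'$ independent uniform clauses on the variables outside $J$. Lemma~\ref{lem:geom} applies to all these formulas.

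Fix such a choice with $r<r_0$, and let $v$ be the variable of $l$. The number $d$ of clauses containing $v$ is binomial with mean at most $k/q$. Except with probability $n^{-3}$, we have $d\le\Delta$ and each of these clauses has at least $k/2$ literals on other variables. Condition on the positions and signs of the occurrences of $v$, and assume that this holds. Delete $v$ from the $d$ clauses to get $C_1',\dots,C_d'$, let $S'$ be the solution set of the other $m'-d$ clauses, and put
\[ A_j=S'\cap B\cap C_1'\cap\dots\cap C_j'. \]
Then $A_d\subseteq S\cap B\subseteq A_0$. The set $A_d$ is invariant under flipping $v$, so $Z(A_d\cap l)=Z(A_d)$ whenever $S'$ is clustered. In that case
\[ D(S\cap B,l)\le F(A_0)-F(A_d)=\sum_{j=1}^dD(A_{j-1},C_j'). \]

Now condition also on $C_1',\dots,C_{j-1}'$, and let $W'$ consist of $W$, $v$ and the variables of these clauses. For each literal $l'$ outside $W'$ we have $\EE[D(A_{j-1},l')^2]\le b_{r+1}$. The literals of $C_j'$ are independent of each other and of $A_{j-1}$. They all lie on $W'$ with probability at most $n^{-3}$, and if $A_{j-1}$ is clustered then each is heavy with probability at most $3\rho$. Summing over the position of a literal outside $W'$ gives
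\[ \EE[D(A_{j-1},C_j')^2]\le5+k(3\rho)^{k/2-1}b_{r+1}. \]
By the Cauchy--Schwarz inequality and $\EE[d^2]\le2k^24^k$, it follows that
\[ b_r\le1+2k^24^k\left(5+k(3\rho)^{k/2-1}b_{r+1}\right)\le2^{3k}+b_{r+1}/2. \]
As $b_{r_0}\le n^2$, we conclude that $b_0\le2^{3k+1}+1\le2^{4k}$.
\end{proof}

\subsection{Averages over the clusters}

When $S_m$ is clustered and $\phi$ is a function of a cluster, write
\[ \av{\phi}=\frac1{Z_m+L}\sum_K\phi(K). \]
Set $\av\phi=0$ otherwise. Inside the brackets we abbreviate $x^K$ to $x$ and $U_K$ to $U$. We also put $\pi=\pi_m=Z_m/(Z_m+L)$.

\begin{lem}\label{lem:cavity}
Let $m$ be admissible and $i\ne j$. Each of
\[ \av{x_i}-\pi h_i,\qquad\av{x_ix_j},\qquad\av{\one_{i\in U}} \]
has second moment $O(\beta^{1.3})$.
\end{lem}

\begin{proof}
Let $I=\{i,j\}$, and let $\cC$ be the family of clauses of $\Phi_m$ that have a literal on $I$. For $C\in\cC$, let $r_C$ be the number of such literals and let $C'$ be what remains when they are deleted. For each of the four literals $l$ on $I$, let $d_l$ count the clauses that contain $l$ and have $r_C=1$. Let $d'$ count the clauses with $r_C\ge2$. These counts are binomial, with $2q\EE[d_l]=k\log2+O(k\theta)$ and $q\EE[d']=O(k^2/n)$. By the Chernoff bound and a union bound, with probability $1-O(\beta^{10})$ we have
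\begin{equation}\label{eq:typical}
|2qd_l-k\log2|\le\beta^{0.4}\ \text{ for all }l,\qquad qd'\le\beta^{0.65},\qquad r_C\le20\ \text{ for all }C.
\end{equation}
By Cauchy--Schwarz the complementary event contributes $O(\beta^5)$ to the second moments. So we condition on the positions and signs of all literals on $I$ and assume (\ref{eq:typical}). Then $|\cC|=O(k/q)$ and $h_i,h_j=O(\beta^{0.4})$.

Next condition on the solution set $S'$ of the clauses outside $\cC$. By Lemma~\ref{lem:geom} we may assume that it is clustered, with $Z'$ clusters. These are invariant under changing the coordinates in $I$, and the clusters of $S_m$ are their nonempty intersections with $S_m$. If $Z'\le n^{20}$ then $\pi\le n^{-10}$ and there is nothing to prove, so assume that $Z'>n^{20}$. The clauses $C'$ are still independent and uniform on the variables outside $I$.

For $\cA\subseteq\cC$, let $Y^-(\cA)$ be the number of clusters of $S'$ whose representative satisfies $C'$ for every $C\in\cA$. Let $Y^+(\cA)$ be the number that are killed by none of these clauses $C'$. Put
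\[ q_C=2^{r_C}q,\qquad p(\cA)=\prod_{C\in\cA}(1-q_C). \]
By (\ref{eq:typical}) we have $p(\cA)\ge q^4/2$, so $Z'p(\cA)\ge n^{10}$. The clause $C'$ is violated by a given representative with probability $q_C$, and it kills a given cluster with probability $q_C(1-O(k\delta))$. It is violated by two given representatives with probability $q_C^2(1+O(k\rho))$. Hence, for either sign,
\[ \EE[Y^\pm(\cA)]=Z'p(\cA)\left(1+O(k^2\delta)\right), \]
and the probability that two given clusters are both counted is at most
\[ \prod_{C\in\cA}\left(1+O(q_C^2k\rho)\right)=1+O(k^2q\rho) \]
times the product of the individual probabilities. Therefore
\begin{equation}\label{eq:Y}
\EE\left[\left(\frac{Y^\pm(\cA)}{Z'p(\cA)}-1\right)^2\right]=O\left(k^4\delta^2+k^2q\rho+n^{-10}\right)=O(\beta^{1.3}).
\end{equation}

For $\tau\in\{-1,1\}^I$, let $\cA_\tau$ be the family of clauses in $\cC$ whose literals on $I$ are all false under $\tau$. With $p_0=\exp(-q\sum_ld_l)$, it follows from (\ref{eq:typical}) that
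\[ p(\cA_\tau)=p_0\left(1+\tau_ih_i+\tau_jh_j+O(\beta^{0.65})\right),\qquad p(\cA_\tau\cup\cA_{\tau'})=O(qp_0)\ \text{ for }\tau\ne\tau'. \]
Let $M_\tau$ be the number of clusters of $S_m$ whose representative equals $\tau$ on $I$, and let $M_*$ be the number on which $x_i$ or $x_j$ is non-constant. Every cluster of $S'$ counted by $Y^-(\cA_\tau)$ contains a point of $S_m$ that equals $\tau$ on $I$, and every cluster that contains such a point is counted by $Y^+(\cA_\tau)$. Thus
\[ M_*\le\sum_{\tau\ne\tau'}Y^+(\cA_\tau\cup\cA_{\tau'}),\qquad Y^-(\cA_\tau)-M_*\le M_\tau\le Y^+(\cA_\tau). \]
By (\ref{eq:Y}) there is a random $\epsilon\ge0$ with $\EE[\epsilon^2]=O(\beta^{1.3})$ such that
\[ \frac{M_*}{Z'p_0}\le\epsilon,\qquad\left|\frac{M_\tau}{Z'p_0}-(1+\tau_ih_i+\tau_jh_j)\right|\le\epsilon\ \text{ for all }\tau. \]
If $\epsilon\le1/2$ then, since $Z_m=\sum_\tau M_\tau$, we get
\[ \frac1{Z_m}\sum_\tau\tau_iM_\tau=h_i+O(\epsilon),\qquad\frac1{Z_m}\sum_\tau\tau_i\tau_jM_\tau=O(\epsilon),\qquad\frac{M_*}{Z_m}=O(\epsilon). \]
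Multiplying by $\pi$ shows that the three quantities in the lemma are $O(\epsilon)$. They are bounded, so this is also true when $\epsilon>1/2$.
\end{proof}

\subsection{The effect of one clause}

We write $\EE_C$ and $\Var_C$ for the mean and variance over the clause $C$ alone.

\begin{lem}\label{lem:one}
Let $m$ be admissible, $C=C_{m+1}=(l_1,\dots,l_k)$ and $D=D(S_m,C)$. Then $\EE[D^2]=O(q^2)$ and
\[ \EE\,\Var_C\Big(D+\pi q\sum_{j=1}^kh(l_j)\Big)=O(q^3+q^2\beta^{1.2}). \]
\end{lem}

\begin{proof}
We may assume that $S_m$ is clustered. Put
\[ \mu=1-e^{-D}=\av{\one_{C\text{ kills }K}},\qquad\nu=\av{\one_{x\text{ violates }C}}\ge\mu. \]
By (\ref{eq:viol}) we have $\EE_C[\nu^2]\le2q^2+1/L$ and $\EE_C[\nu^3]\le2q^3+3/L$. When $D\le2$ we have $D=O(\mu)$ and $(D-\mu)^2=O(\mu^3)$. Together with Lemma~\ref{lem:tail} this gives
\[ \EE[D^2]=O(q^2),\qquad\EE[(D-\mu)^2]=O(q^3). \]

A cluster $K$ contributes to $\nu-\mu$ only if $x^K$ violates $C$ and $C$ meets $U_K$. Two distinct clusters $K,K'$ both do so with probability $O(q^2k^2\delta^2+q^2k|U_K\cap U_{K'}|/n)$. The two terms correspond to $C$ meeting $U_K$ and $U_{K'}$ in different positions or in the same position. So Lemma~\ref{lem:cavity} gives
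\[ \EE[(\nu-\mu)^2]=O\Big(q^2k^2\delta^2+\frac{q^2k}n\sum_i\EE\left[\av{\one_{i\in U}}^2\right]+\frac1L\Big)=O(q^2\beta^{1.2}). \]

It remains to prove the variance bound with $\nu$ in place of $D$. We have
\[ \nu=q\pi-q\sum_j\av{x(l_j)}+q\sum_{A\subseteq[k],\,|A|\ge2}(-1)^{|A|}\Big\langle\prod_{j\in A}x(l_j)\Big\rangle. \]
As the signs of the literals are independent, terms that belong to different subsets of $[k]$ are orthogonal. Hence
\[ \Var_C\Big(\nu+\pi q\sum_jh(l_j)\Big)=\frac{q^2k}n\sum_i\left(\av{x_i}-\pi h_i\right)^2+\frac{q^2}{(Z_m+L)^2}\sum_{K,K'}g\big(R(x^K,x^{K'})\big). \]
The pairs with $K=K'$ contribute at most $1/L$. By (\ref{eq:g}) the others contribute at most
\[ \frac{q^2k^2}{(Z_m+L)^2}\sum_{K,K'}R(x^K,x^{K'})^2=\frac{q^2k^2}{n^2}\sum_{i,j}\av{x_ix_j}^2. \]
Since $1/n\le\beta^{1.3}$, Lemma~\ref{lem:cavity} bounds the expectation of the total by $O(q^2k^2\beta^{1.3})=O(q^2\beta^{1.2})$.
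\end{proof}

\subsection{Proof of Proposition~\ref{prop:fluct}}

We begin by locating $m_0$. If $S_{m(2)}$ is clustered and $Z_{m(2)}\le e^{n\theta/2}$, then (\ref{eq:decay}) shows that $\Phi_{m(1)}$ is satisfiable with conditional probability $o(1)$. So Lemma~\ref{lem:sat} implies that $\EE[F_{m(2)}]\ge n\theta/3$, which is much larger than $\log L+kw$. On the other hand $\EE|S_{m(0)}|\le1$, so $\EE[F_{m(0)}]\le\log(L+1)$. By Lemma~\ref{lem:one}, consecutive values of $\EE[F_m]$ differ by $O(q)$. Hence $m(2)<m_0\le m(0)$ and $a=\log L+kw+o(1)$.

For the rest of the proof let $m=m_0$. The Efron--Stein inequality \cite{es} states that a symmetric function $X$ of the independent identically distributed clauses $C_1,\dots,C_m$ satisfies $\Var(X)\le m\,\EE\Var_{C_m}(X)$. Write $C_m=(l_1,\dots,l_k)$, and let $h$ and $\pi$ refer to $\Phi_{m-1}$. Then
\[ F_m-F_{m-1}=-D(S_{m-1},C_m),\qquad Q_m-Q_{m-1}=q\sum_jh(l_j)+O(k^2q^2), \]
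and $\Var_{C_m}(q\sum_jh(l_j))=\frac{q^2k}n\sum_ih_i^2$. Lemma~\ref{lem:one} and (\ref{eq:small}) now give
\begin{align}
\Var(F_m)&\le o(w^2)+2mq^2k\,\EE[h_1^2]=O(w^2),\label{eq:v1}\\
\Var(F_m-Q_m)&\le o(w^2)+3mq^2k\,\EE[(1-\pi)^2h_1^2]\le o(w^2)+O(\sigma^2)\sqrt{\EE[1-\pi]}.\label{eq:v2}
\end{align}
By (\ref{eq:v1}) and Chebyshev's inequality, $F_m\ge\log L+kw/2$ whp. It follows that $\log Z_m=F_m+o_P(1)$ and that $1-\pi\le Le^{-F_m}=o_P(1)$. So the right side of (\ref{eq:v2}) is $o(w^2)$, and $\log Z_m=a+\sigma\xi+o_P(w)$.

Finally we show that $\xi$ is asymptotically normal. Let $d_i=d_i^++d_i^-$ be the degree of $i$ in $\Phi_m$. It is binomial with mean $\bar d=km/n\sim k\log2/q$, and $\sum_id_i=km$. Therefore
\[ \sigma\xi=\frac{q^2}2\sum_i\left((d_i^+-d_i^-)^2-d_i\right). \]
Given the degrees, the summands are independent with mean $0$, variance $2d_i(d_i-1)$ and fourth moment $O(d_i^4)$. As $\EE\sum_i(d_i-\bar d)^2\le n\bar d$, the conditional variance of $\sigma\xi$ is $(1+o_P(1))q^4n\bar d^2/2=(1+o_P(1))\sigma^2$. Also $q^8\sum_id_i^4=O_P(\sigma^4/n)$. Lyapunov's central limit theorem completes the proof. \qed

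\section{The limit law}\label{sec:law}

In this section we prove Theorem~\ref{main} with $m^*=m_0+a/q$. Define
\[ \Gamma=q(T-m_0)-\log Z_{m_0}, \]
which is finite whp. By Proposition~\ref{prop:fluct},
\begin{equation}\label{eq:decomp}
q(T-m^*)=\Gamma+\sigma\xi+o_P(w).
\end{equation}
Passing to a subsequence, we may assume that $\sigma$ has a limit in $[0,\infty]$ and that one of the two cases below holds throughout. In each case (\ref{eq:decomp}) will show that $q(T-m^*)/w$ and $(G+\sigma N)/w$ have the same limiting distribution. This distribution is continuous, so the distribution functions converge uniformly, and Theorem~\ref{main} follows.

\subsection{Case 1: $\sigma\le n^{0.1}$}

We show that $(\Gamma,\xi)$ converges in distribution to $(G,N)$. In this case $q\le n^{-0.4}$ and $\delta\le n^{-0.32}$. Condition on $\Phi_{m_0}$, which determines $\xi$. We may assume that $S_{m_0}$ is clustered and that $Z=Z_{m_0}$ satisfies $n\le Z\le\exp(n^{0.2})$.

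Fix a real $y$ and add $j=\lfloor(\log Z+y)/q\rfloor$ further clauses. Let $Y^-$ be the number of representatives that satisfy all of them, and let $Y^+$ be the number of clusters killed by none of them. Then $Y^-\le Z_{m_0+j}\le Y^+$. By (\ref{eq:viol}) and inclusion--exclusion, for each fixed $r$ the $r$th factorial moment of $Y^-$ is
\[ Z(Z-1)\cdots(Z-r+1)\left(1-rq+O(q^2)\right)^j=e^{-ry}+o(1). \]
So $Y^-$ is asymptotically Poisson with mean $e^{-y}$. Moreover $\EE[Y^+]\le Ze^{-jq(1-k\delta)}=e^{-y}+o(1)$, so $Y^+=Y^-$ whp. Hence
\[ \PP(\Gamma\le y\mid\Phi_{m_0})=\PP(Z_{m_0+j}=0\mid\Phi_{m_0})=e^{-e^{-y}}+o(1), \]
as required.

\subsection{Case 2: $\sigma>n^{0.1}$}

We show that $\Gamma=o_P(\sigma)$. Now $\log L=o(\sigma)$ and $a\sim k\sigma$. By (\ref{eq:decay}), whp
\[ q(T-m_0)\le\frac{\log Z_{m_0}+k}{1-k\delta}=\log Z_{m_0}+o_P(\sigma). \]
This is the upper bound on $\Gamma$. It also shows that $T\le m_0+M$ whp, where $M=\lceil2a/q\rceil$. Every integer from $m_0$ to $m_0+M$ is admissible.

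For the lower bound let $D_j=F_j-F_{j+1}$ and $\mu_j=1-e^{-D_j}$, so that $\mu_j\le D_j\le\mu_j+D_j^2/2$. A new clause removes each of the $Z_j$ points in the definition of $Z(S_j)$ with probability $q$. Therefore $\EE[\mu_j\mid\Phi_j]\le q$, and
\[ F_{m_0}-F_m-q(m-m_0)\le\sum_{j=m_0}^{m-1}\left(\mu_j-\EE[\mu_j\mid\Phi_j]\right)+\frac12\sum_{j=m_0}^{m-1}D_j^2. \]
We have $\EE[D_j^2]=O(q^2)$ by Lemma~\ref{lem:one}. So by the inequalities of Doob and Markov, the maximum of the right side over $m_0\le m\le m_0+M$ is $O_P(\sqrt{Mq^2}+Mq^2)=o_P(\sigma)$. Taking $m=T$ and using $F_T=\log L$ gives $\Gamma\ge-o_P(\sigma)$. This completes the proof of Theorem~\ref{main}.

\section{The location of the window for $k\sqrt n=O(2^k)$}\label{sec:loc}

We now prove Theorem~\ref{location}. Since $m^*=m_0+a/q$, the task is to express $a$ in terms of $m_0$ with an error $o(1)$. Throughout this section $m=m_0$, and we put
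\[ t=mq/n=\log2+O(\theta),\qquad u=e^{-kt}\sim q,\qquad s_1=10nq+\log n. \]
The hypothesis gives $k=\Theta(\log n)$, $a=O(\log n)$, $\delta\le n^{-0.4}$, $s_1<\delta n$ and
\begin{equation}\label{eq:regime}
nk^2q^2+k^2qs_1+k^2s_1^2/n=O(1).
\end{equation}

A clause {\em supports} a variable $v$ under a partial assignment if it has one true literal, which is on $v$, and $k-1$ false literals. A {\em cover} is a valid partial assignment under which every variable that is set is supported by some clause. Let $Y$ be the number of covers of $\Phi_m$ with fewer than $\delta n$ unset variables. A cover is {\em rigid} if it has at most $s_1$ unset variables and
\begin{enumerate}
\item[(a)] each unset variable has at most one occurrence in total among the clauses that have no true literal;
\item[(b)] there is no nonempty collection $V$ of at most $2\delta n$ set variables such that every clause supporting a variable of $V$ has a false literal on $V$.
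\end{enumerate}
Let $Y'$ be the number of rigid covers.

\begin{lem}\label{lem:sandwich}
Every rigid cover extends to a solution, and solutions that extend different rigid covers are at distance at least $\delta n$. Moreover $Y'\le Z_m\le Y$ whp.
\end{lem}

\begin{proof}
Let $\eta$ be a rigid cover. By (a), each clause with no true literal has two unset variables that occur in no other such clause. So $\eta$ extends to a solution, and the value of any one unset variable may be prescribed. In particular $\eta$ is determined by the set of solutions that extend it.

Let $y$ be a solution within distance $2\delta n$ of an extension of $\eta$, and let $V$ consist of the set variables on which $y$ disagrees with $\eta$. A clause supporting a variable of $V$ is satisfied by $y$, so one of its literals that is false under $\eta$ lies on $V$. By (b), $V$ is empty, so $y$ extends $\eta$. Consequently, if two rigid covers extend to solutions at distance less than $\delta n$, then they have the same extending solutions and are equal. It follows that $Y'\le Z_m$ when $S_m$ is clustered.

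For the upper bound, start from the representative of a cluster and repeatedly unset a variable that no clause supports. Each step preserves validity, so the process ends in a cover. Outside the exceptional event of Lemma~\ref{lem:geom}, fewer than $\delta n$ variables become unset, and so different clusters give different covers.
\end{proof}

We handle the support condition with an occupancy estimate.

\begin{lem}\label{lem:occ}
Suppose that $m$ balls are thrown independently, and that each of $n'\le2n$ disjoint bins receives a given ball with probability $p$, where $mp=kt+O(1)$. Then all of these bins are occupied with probability $\exp\{-n'e^{-mp}+o(1)\}$.
\end{lem}

\begin{proof}
Let $\Delta=\sqrt{kms_1}$. By (\ref{eq:regime}), both $p\Delta$ and $nqp\Delta$ are $o(1)$. So if the number of balls is Poisson with mean $m\pm\Delta$, the probability in question is
\[ \left(1-e^{-(m\pm\Delta)p}\right)^{n'}=\exp\{-n'e^{-mp}+o(1)\}\ge e^{-O(s_1)}. \]
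The probability increases with the number of balls, and each Poisson variable falls on the wrong side of $m$ with probability at most $e^{-ks_1/4}$.
\end{proof}

\subsection{First moment}

\begin{lem}\label{lem:first}
We have
\[ \EE[Y']\sim\EE[Y]\sim2^n(1-q)^m\exp\left\{-\frac{nu}2-\frac{\log2}8nk^2q^2\right\}. \]
\end{lem}

\begin{proof}
Fix $\eta$ with $s=fn\le s_1$ unset variables. We have $\psi(f)=1+kf-\frac32k(k-1)f^2+O(k^3f^3)$, so (\ref{eq:regime}) gives
\[ \PP(\eta\text{ is valid})=(1-q\psi(f))^m=(1-q)^mu^s\exp\left\{\frac{3tk^2s^2}{2n}+o(1)\right\}. \]
Given validity the clauses are independent, and each supports a given set variable with probability
\[ p=\frac{kq(1-f)^{k-1}}{n(1-q\psi(f))}. \]
Here $mp=kt-k^2tf+O(kq+kf+k^3f^2)$, so Lemma~\ref{lem:occ} gives
\begin{equation}\label{eq:supp}
\PP(\eta\text{ is a cover}\mid\eta\text{ is valid})=\exp\{-nu-tk^2us+o(1)\}=e^{-nu+O(1)}.
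\end{equation}
There are $\binom ns2^{n-s}\sim2^n(n/2)^s/s!$ choices of $\eta$. Hence the values $s\le s_1$ contribute to $\EE[Y]$ the amount
\[ (1+o(1))\,2^n(1-q)^me^{-nu/2}\sum_{s\le s_1}e^{-nu/2}\frac{(nu/2)^s}{s!}\exp\left\{\frac{3tk^2s^2}{2n}-tk^2us\right\}. \]
The last exponent is bounded for $s\le s_1$. If $s$ is Poisson with mean $nu/2$, then $s\le s_1$ whp and this exponent is $-tnk^2u^2/8+o_P(1)$. This gives the expression in the lemma. By (\ref{eq:psi}), a value $s_1<s<\delta n$ contributes at most
\[ 2^n(1-q)^m\frac{\left((1+o(1))nq/2\right)^s}{s!}\le2^n(1-q)^m\,7^{-s}, \]
and the sum of these terms is negligible.

It remains to show that a fixed $\eta$ with $s\le s_1$ is rigid whp, given that it is a cover. Let $c_v$ be the number of clauses that support $v$, and let $j=\lceil n/k^2\rceil$. Given validity, the probability that some $j$ set variables all have $c_v\le1$ is at most
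\[ \binom nj\,\PP\left(\mathrm{Bin}(m,jp)\le j\right)\le(ek^2)^je^{-jk/4}\le e^{-n/k^2}. \]
This is much smaller than (\ref{eq:supp}). So we may condition on $\eta$ being a cover and on which clauses support which variables, and assume that at most $n/k^2$ variables have $c_v=1$. The clauses remain independent.

Each clause that supports no variable is a uniform clause conditioned on an event of probability $1-O(kq)$. Fix an unset variable $v$. The probability that such a clause has no true literal and contains $v$ twice is $O(k^2q/n^2)$. The probability that it has no true literal and contains $v$ together with a second unset literal is $O(k^2qs/n^2)$. Hence (a) fails with probability $O(k^2s/n+k^4s^3/n^2)=o(1)$.

The false literals of the supporting clauses lie on independent uniform set variables. So a given $V$ of size $r\le2\delta n$ violates (b) with probability at most $\prod_{v\in V}z^{c_v}$, where $z=2kr/n\le4k\delta$. The sum over all $V$ of size $r$ is at most
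\[ \frac1{r!}\Big(\sum_{v\text{ set}}z^{c_v}\Big)^r\le\left(\frac{ezn(k^{-2}+z)}r\right)^r\le\left(\frac6k\right)^r. \]
Summing over $r\ge1$ shows that (b) holds whp.
\end{proof}

\subsection{Second moment}

\begin{lem}\label{lem:second}
We have $\EE[Y'^2]=O(\EE[Y]^2)$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:sandwich} and Proposition~\ref{prop:fluct} show that $\EE[Y]\to\infty$, so it is enough to count pairs of distinct rigid covers $\eta,\eta'$. Extend each rigid cover to a solution. By Lemmas~\ref{lem:sandwich} and~\ref{lem:geom}, the expected number of pairs whose extensions have overlap outside $[-\rho,\rho]$ is $o(1)$. For the other pairs, $R=\frac1n\sum_i\eta_i\eta_i'$ satisfies $|R|\le2\rho$. Fix $\eta,\eta'$ with this property, each with at most $s_1$ unset variables.

At most a fraction $(1+R)/4$ of the literals are false under both. So a clause is forbidden for both with probability at most $q^2(1+O(k|R|+ks_1/n))$, while it is forbidden for each with probability at least $q$. Therefore
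\[ \PP(\text{both are valid})\le\PP(\eta\text{ is valid})\,\PP(\eta'\text{ is valid})\exp\{O(kqn|R|)+o(1)\}. \]

Now condition on both being valid. A clause supports a variable under $\eta$ and also a variable under $\eta'$ with probability $O(k^2q^2)$. By the Chernoff bound there is $j=O(nk^2q+1)$ such that there are more than $j$ such clauses with probability at most $e^{-2nu}$. Reveal these clauses, and suppose that there are at most $j$. Each set variable of $\eta$, and each set variable of $\eta'$, requires support, and at least $2n-2s_1-2j$ of these requirements are not yet met. Each remaining clause meets at most one requirement, and it meets a given one with probability at most $p=(kq/n)(1+O(q))$. By monotonicity, Lemma~\ref{lem:occ} and (\ref{eq:regime}), all are met with probability at most
\[ \exp\left\{-(2n-2s_1-2j)\,u\,(1-O(kq))+o(1)\right\}=O(e^{-2nu}). \]
Comparing with (\ref{eq:supp}), we conclude that
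\[ \PP(\text{both are covers})\le\PP(\eta\text{ is a cover})\,\PP(\eta'\text{ is a cover})\exp\{O(1+kqn|R|)\}. \]

The two probabilities on the right depend only on the numbers of unset variables. Fix the unset variables and average over all values of the others. Then $nR$ is a sum of at most $n$ independent signs, so the last factor has average at most $2\exp\{O(1+nk^2q^2)\}=O(1)$. Summing over the choices of unset variables proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{location}}

By Lemmas~\ref{lem:first} and~\ref{lem:second}, the variables $Y'/\EE[Y]$ are uniformly integrable and their means tend to $1$. By Lemmas~\ref{lem:sandwich} and~\ref{lem:first} and Proposition~\ref{prop:fluct},
\[ \frac{Y'}{\EE[Y]}=\frac{Z_m}{\EE[Y]}+o_P(1)=\frac{e^a}{\EE[Y]}\,e^{\sigma\xi+o_P(1)}+o_P(1). \]
Consider a subsequence on which $\sigma\to\sigma_0$ and $e^a/\EE[Y]\to c_0\in[0,\infty]$. Tightness forces $c_0<\infty$, and uniform integrability then gives $c_0e^{\sigma_0^2/2}=1$. Hence $a=\log\EE[Y]-\sigma^2/2+o(1)$, that is,
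\[ mq+a=n\log2-\frac{nqt}2-\frac{nu}2-\left(\frac{\log2}8+\frac{\log^22}4\right)nk^2q^2+o(1). \]
As $a=O(\log n)$, this shows that $t=\log2+O(q+n^{-1}\log n)$. So $nqt=nq\log2+o(1)$ and $nu=nq+o(1)$. The left side equals $qm^*$, which gives the formula for $m^*$. If $k\sqrt n=o(2^k)$ then $\sigma=o(1)$ and $nk^22^{-k}=o(2^k)$, so the last assertion follows from Theorem~\ref{main}. \qed

\section{Conclusion}\label{sec:concl}

We end with one consequence of the proof and one problem that it leaves open.

\begin{itemize}

\item In the Gaussian range, satisfiability inside the window can be read off from the literal degrees. Suppose that $k\to\infty$, $2^k=o(k\sqrt n)$ and $m=m^*+O(k\sqrt n)$. Section~\ref{sec:law} shows that $q(T-m^*)=Q_{m_0}-\EE Q_{m_0}+o_P(\sigma)$. The sequence $Q_j-\EE Q_j$ is a martingale whose increments have variance $O(k^2q^3)$, and $m-m_0=O(k\sigma/q)$. So it changes by $o_P(\sigma)$ between $m_0$ and $m$. It follows that whp $\Phi_m$ is satisfiable if and only if
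\[ \sum_{i=1}^n(d_i^+-d_i^-)^2>km+2^{k+1}(m-m^*). \]

\item We have not found a formula for $m^*$ when $2^k=o(k\sqrt n)$. In that range our argument places $m^*/n$ only within $O(2^{k/10})$ of $2^k\log2$. In view of Theorem~\ref{location}, we expect that the limiting threshold for fixed $k$ gives the correct center throughout.
\begin{conj}
Theorem~\ref{main} holds with $m^*=\alpha_kn$.
\end{conj}
A proof along the present lines would require a form of Lemma~\ref{lem:cavity} in which $h_i$ is replaced by the full survey propagation marginal and the error decays with $n$ as well as with $k$.

\end{itemize}

\end{document}
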